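\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\op}{\mathopen]}
\newcommand{\cl}{\mathclose[}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Generic absence of embedded eigenvalues for hyperbolic polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
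\maketitle

\section{Introduction}

In this article we prove that, in every dimension, the generic convex hyperbolic polytope with one cusp has no eigenvalue embedded in the continuous spectrum of its Neumann Laplacian. We fix the polytope as a projective object and vary the quadratic form that defines the hyperbolic metric. Let $n\geq 2$, let $\Ccal\subset\R^{n+1}$ be a pointed convex polyhedral cone with nonempty interior, and let $v_0,\dots,v_N$ generate its extreme rays. Among quadratic forms on $\R^{n+1}$, consider
$$
\Qcal\,:=\,\{\,q \text{ of signature }(n,1)\,:\ q(v_0)=0,\ \ q(v_i)<0 \text{ and } q(v_0,v_i)<0 \text{ for } i\geq 1\,\}.
$$
This is an open subset of the vector space of forms that vanish at $v_0$. Each $q\in\Qcal$ turns the set of rays of $\Ccal$ into a convex polytope $P_q$ of finite volume in hyperbolic $n$-space, whose only ideal vertex is $v_0$. Every convex polytope with exactly one ideal vertex arises in this way. If $\Ccal$ is simplicial, then $P_q$ runs through all hyperbolic $n$-simplices with one ideal vertex. The Neumann Laplacian of $P_q$ has essential spectrum $[(n-1)^2/4,\infty\cl$.

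\begin{thm}\label{thm:main}
There exists a meagre set $\Zcal\subset\Qcal$ of Lebesgue measure zero such that, for $q\notin\Zcal$, the Neumann Laplacian of $P_q$ has no eigenvalue in $[(n-1)^2/4,\infty\cl$. In particular, it has only finitely many eigenvalues.
\end{thm}

Eigenvalues below the essential spectrum are stable under perturbation, so genericity alone does not remove them. They are absent when the polytope is thin.

\begin{thm}\label{thm:constants}
There exists a nonempty open set $\Ucal\subset\Qcal$ such that, for $q\in\Ucal\setminus\Zcal$, each square-integrable Neumann eigenfunction of $P_q$ is constant.
\end{thm}

The instability of embedded eigenvalues in the presence of a cusp was established by Colin de Verdi\`ere \cite{CdV}, with perturbations that do not keep the curvature constant. In constant curvature only finitely many parameters are available. Phillips and Sarnak \cite{PS} found a condition under which a cusp form on a hyperbolic surface is destroyed by a deformation, and their work led to the conjecture that embedded eigenvalues are absent from the generic surface unless a symmetry forces them. They proposed the Neumann problem on a hyperbolic triangle with one cusp as a model case (see the introduction of \cite{HJ18}). After results of Wolpert \cite{Wol} and Judge \cite{Jud} that depend on hypotheses about multiplicities, Hillairet and Judge \cite{HJ18} proved that the generic triangle with one cusp has no nonconstant Neumann eigenfunction. Their theorem contains the case $n=N=2$ of Theorem \ref{thm:main}, and it is the closest earlier result.

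For $n\geq3$, Mostow--Prasad rigidity prevents one from deforming a hyperbolic manifold of finite volume, but polytopes still deform. Grunewald and Huntebrinker \cite{GH} studied numerically the eigenvalues of three-dimensional polyhedra with one cusp. To our knowledge, no noncompact hyperbolic polytope of finite volume and dimension at least three was known to have only finitely many Neumann eigenvalues. An exceptional set is needed in general: if $P_q$ has a hyperplane of symmetry, then the odd functions contribute infinitely many embedded eigenvalues. Our theorems say nothing about an individual Coxeter polytope, and we do not treat polytopes with several ideal vertices.

As in \cite{HJ18}, we suppose that an analytic eigenvalue branch carries cusp forms, and we follow it while the cusp becomes thin. We use the observation, exploited in \cite{HJ11}, \cite{HJ18} and \cite{HJ24}, that the Feynman--Hellmann formula provides a sequence of parameters along which the longitudinal energy is negligible. The proof in \cite{HJ18} continues with a fine analysis of the crossings with the branches of a model operator, in which the cross-section is an interval. We replace this analysis by a compactness argument at the floor of the polytope, which works for any cross-section. It shows that the traces of the cusp forms on the floor converge to an eigenfunction of the cross-section, and an exact flux identity forces two moments of this eigenfunction to vanish. For a triangle, this is already a contradiction. In higher dimensions the cross-section is a Euclidean polytope whose eigenfunctions are unknown, and we rule out the vanishing of the moments by an induction on the dimension.

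The paper is organized as follows. In \S\ref{sec:thin} we prove the convergence of traces, simultaneously for thin cusps and for thin Euclidean cones. In \S\ref{sec:cusp} we deduce a criterion for the generic absence of cusp forms in terms of the cross-section. In \S\ref{sec:cones} we construct, in each dimension, a Euclidean simplex to which the criterion applies, and in \S\ref{sec:proj} we pass from simplices to arbitrary convex polytopes by projective deformation. Theorems \ref{thm:main} and \ref{thm:constants} are proved in \S\ref{sec:poly}. Appendices \ref{sec:analytic} and \ref{sec:spectrum} contain the standard facts that we use about analytic eigenbranches and about domains with a cusp.

Throughout, an \emph{eigenfunction} is a nonzero real function $u\in H^1$ such that $\int\nabla u\cdot\nabla v=\lambda\int uv$ for all $v\in H^1$. The letter $B$ denotes a bounded convex open subset of $\R^m$ with $m\geq1$, and $\|b\|_{\Lip}=\sup|b|+\sup|\nabla b|$. In the application to $P_q$ we have $m=n-1$.

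\section{Eigenfunctions of thin cusps and thin cones}\label{sec:thin}

Let $0=\mu_0<\mu_1\leq\mu_2\leq\cdots$ be the Neumann eigenvalues of $B$. We consider two profiles:
$$
\rho(t)=e^{-t},\ \ t_*=\infty\quad\text{(cusp)},\qquad\qquad \rho(t)=1-t,\ \ t_*=1\quad\text{(cone)}.
$$
In both cases $0<\rho\leq1$ and $-\rho'\geq\rho$ on $[0,t_*\cl$. In this section $\eps$ runs through a sequence of positive numbers that tends to zero. For each $\eps$ we are given the space
$$
X_\eps=\{(x,t)\,:\,x\in B,\ b_\eps(x)<t<t_*\}\quad\text{with the metric}\quad g_\eps=dt^2+\eps^2\rho(t)^2\,\gamma_\eps,
$$
and an eigenfunction $u_\eps$ of $X_\eps$ with eigenvalue $E_\eps/\eps^2>0$. We assume the following:
\begin{enumerate}
\item[H1.] $\gamma_\eps$ is a smooth metric on $\overline B$ that converges uniformly to the Euclidean metric.
\item[H2.] $\|b_\eps\|_{\Lip}=O(\eps^2)$.
\item[H3.] $E_\eps$ converges to a number $E\in[0,\infty\cl$.
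\end{enumerate}
The graph of $b_\eps$ is the \emph{floor} of $X_\eps$, and $h_\eps(x):=u_\eps(x,b_\eps(x))$ is the trace of $u_\eps$ on the floor. The longitudinal and transversal energies of $u_\eps$ are
$$
K_\eps:=\int_{X_\eps}\eps^2\,|\partial_tu_\eps|^2\,\rho^m\,dt\,d\gamma_\eps,\qquad
T_\eps:=\int_{X_\eps}\rho^{-2}\,|\nabla_xu_\eps|_{\gamma_\eps}^2\,\rho^m\,dt\,d\gamma_\eps,
$$
where $d\gamma_\eps$ is the Riemannian measure on $B$.

\begin{prop}\label{prop:trace}
Suppose that $E=0$ or that $K_\eps/(K_\eps+T_\eps)\to0$. Then, after passing to a subsequence and multiplying each $u_\eps$ by a constant, $h_\eps$ converges in $L^2(B)$ to an eigenfunction of $B$.
\end{prop}

The proof uses three lemmas. Constants $c,C>0$ do not depend on $\eps$, and $\eps$ is always small. Set $U_\eps(x,z):=u_\eps(x,\eps z)$. We normalize $u_\eps$ by its mass near the floor:
\begin{equation}\label{eq:norm}
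\int_B\int_{b_\eps(x)/\eps}^{2}U_\eps^2\,dz\,d\gamma_\eps\,=\,1 .
\end{equation}
Let $(\phi_{\eps,j})_{j\geq0}$ be an orthonormal basis of eigenfunctions of $(B,\gamma_\eps)$, with ordered eigenvalues $\mu_{\eps,j}$. By H1 and the min-max principle, $\mu_{\eps,j}\to\mu_j$. After a diagonal extraction, each $\phi_{\eps,j}$ converges in $L^2(B)$, and the limits $\phi_j$ form an orthonormal basis of eigenfunctions of $B$. For $t\geq\eps$ we may expand $u_\eps=\sum_ju_{\eps,j}(t)\,\phi_{\eps,j}(x)$, and the coefficients satisfy
\begin{equation}\label{eq:mode}
\eps^2\rho^{-m}\big(\rho^m u_{\eps,j}'\big)'\,=\,\big(\mu_{\eps,j}\,\rho^{-2}-E_\eps\big)\,u_{\eps,j}.
\end{equation}

\begin{lem}\label{lem:limit}
There exist numbers $c_j$, not all zero, such that the function
$$
U(x,z)=\sum_{\mu_j\leq E}c_j\,\phi_j(x)\,\cos\big(z\sqrt{E-\mu_j}\,\big)
$$
has the following property. Along a subsequence, $U_\eps\to U$ in $L^2(B\times\op1,R\cl)$ for each $R>1$, and $h_\eps\to U(\cdot,0)$ in $L^2(B)$. Moreover, for each $R$, the $H^1$ norm of $U_\eps$ on $\{b_\eps/\eps<z<R\}$ is bounded.
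\end{lem}

\begin{proof}
Suppose that $\mu_{\eps,j}\geq E_\eps$. Let $\chi(t)$ be smooth and nondecreasing, equal to $0$ for $t\leq\eps$ and equal to $1$ near $t_*$. Using $\chi\,u_{\eps,j}\,\phi_{\eps,j}\in H^1(X_\eps)$ as a test function, we find
$$
\eps^2\int\chi'\,u_{\eps,j}\,u_{\eps,j}'\,\rho^m\,dt
=-\int\chi\,\Big(\eps^2|u_{\eps,j}'|^2+(\mu_{\eps,j}\rho^{-2}-E_\eps)\,u_{\eps,j}^2\Big)\rho^m\,dt\,\leq\,0 .
$$
Since $\chi$ is arbitrary, we conclude that
\begin{equation}\label{eq:mono}
u_{\eps,j}^2\ \text{ is nonincreasing on }[\eps,t_*\cl\quad\text{whenever }\mu_{\eps,j}\geq E_\eps .
\end{equation}

Fix $J$ with $\mu_J>E$. By (\ref{eq:norm}) and (\ref{eq:mono}), we have $\sum_{j\geq J}u_{\eps,j}(\eps z)^2\leq1$ for $z\geq2$. For each $j<J$, equation (\ref{eq:mode}), written in the variable $z$, has uniformly bounded coefficients on $[1,R]$. Its solution $u_{\eps,j}(\eps z)$ is bounded in $L^2(\op1,2\cl)$, and hence is uniformly bounded on $[1,R]$. So $U_\eps$ is bounded in $L^2(\{z<R\})$ for each $R$. Testing the eigenvalue equation with $\zeta(z)^2U_\eps$, where $\zeta=1$ for $z\leq R$ and $\zeta=0$ for $z\geq R+1$, gives the $H^1$ bound.

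We have $\|b_\eps/\eps\|_{\Lip}\to0$. Thus the functions $U_\eps(x,z+b_\eps(x)/\eps)$ are bounded in $H^1(B\times\op0,R\cl)$, and in these sheared coordinates the metric $\eps^{-2}g_\eps$ converges uniformly on $B\times\op0,R\cl$ to the Euclidean metric. Along a subsequence, these functions converge weakly in each $H^1(B\times\op0,R\cl)$ to a weak solution $U$ of the Neumann problem $-\Delta U=EU$ on $B\times\op0,\infty\cl$. The embedding into $L^2$ and the trace map are compact. Together with the $H^1$ bound, which controls the effect of the shear, this gives the asserted convergences. It also shows that $U$ has norm one in $L^2(B\times\op0,2\cl)$.

The coefficient $U_j(z)$ of $\phi_j$ in $U$ satisfies $U_j''=(\mu_j-E)U_j$ and $U_j'(0)=0$. If $\mu_j>E$, then $U_j$ is a multiple of a hyperbolic cosine, whereas $U_j^2$ is nonincreasing for $z\geq1$ by (\ref{eq:mono}). Hence $U_j=0$.
\end{proof}

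From now on we work along the subsequence of Lemma \ref{lem:limit}. The next lemma shows that the normalization at the floor controls the transversal energy on all of $X_\eps$. The proof uses a monotone quantity of the classical Sonin type.

\begin{lem}\label{lem:T}
The sequence $T_\eps$ is bounded.
\end{lem}

\begin{proof}
By the $H^1$ bound of Lemma \ref{lem:limit}, the region $\{t<2\eps\}$ contributes $O(\eps)$ to $T_\eps$, and there exists $t_\eps\in\op\eps,2\eps\cl$ such that
\begin{equation}\label{eq:slice}
\sum_j\Big(u_{\eps,j}(t_\eps)^2+\eps^2\,u_{\eps,j}'(t_\eps)^2\Big)\,\leq\,C .
\end{equation}
Fix $j\geq1$ and let $w=\rho^{m/2}u_{\eps,j}$. The contribution of the mode $j$ to $T_\eps$ on $\{t>t_\eps\}$ is $\mu_{\eps,j}\int_{t_\eps}^{t_*}w^2\rho^{-2}\,dt$. In particular this integral is finite. Equation (\ref{eq:mode}) becomes $\eps^2w''=(\nu\rho^{-2}-\widetilde E)\,w$, where
$$
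(\nu,\widetilde E)=\Big(\mu_{\eps,j},\ E_\eps-\tfrac{m^2}{4}\eps^2\Big)\ \text{ (cusp)},\qquad
(\nu,\widetilde E)=\Big(\mu_{\eps,j}+\tfrac{m(m-2)}{4}\eps^2,\ E_\eps\Big)\ \text{ (cone)}.
$$
For small $\eps$ we have $2\nu\geq\mu_{\eps,j}$ for all $j\geq1$. The function $S=\eps^2|w'|^2+(\widetilde E-\nu\rho^{-2})\,w^2$ satisfies
$$
S'\,=\,2\nu\,\rho'\rho^{-3}\,w^2\,\leq\,-\mu_{\eps,j}\,w^2\rho^{-2}.
$$

We claim that $\lim_{t\to t_*}S\geq0$. Since $S\geq-(|\widetilde E|+\nu)\,w^2\rho^{-2}$, it suffices to see that $\liminf_{t\to t_*}w^2\rho^{-2}=0$. For the cusp, this holds because $w^2\rho^{-2}$ is integrable on a half-line. For the cone, $\rho=0$ is a regular singular point with exponents $\frac12\pm\kappa$, where $\kappa=(\frac14+\nu\eps^{-2})^{1/2}>\frac12$. The integrability of $w^2\rho^{-2}$ excludes the smaller exponent, and so $w/\rho\to0$.

Integration from $t_\eps$ to $t_*$ now gives
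$$
\mu_{\eps,j}\int_{t_\eps}^{t_*}w^2\rho^{-2}\,dt\,\leq\,S(t_\eps)\,\leq\,\eps^2w'(t_\eps)^2+E_\eps\,w(t_\eps)^2
\,\leq\,C\Big(u_{\eps,j}(t_\eps)^2+\eps^2u_{\eps,j}'(t_\eps)^2\Big),
$$
where $C$ does not depend on $j$. We sum over $j\geq1$ and use (\ref{eq:slice}).
\end{proof}

\begin{lem}\label{lem:K}
If $c_j\neq0$ for some $j$ with $\mu_j<E$, then $\liminf K_\eps>0$.
\end{lem}

\begin{proof}
Write $v=u_{\eps,j}$ and $p=E_\eps-\mu_{\eps,j}\rho^{-2}$. There exists $\delta\in\op0,\frac12\cl$ such that $p\geq\delta$ on $[0,\delta]$ for all small $\eps$. By (\ref{eq:mode}), the function $F=\eps^2|v'|^2+p\,v^2$ satisfies
$$
|F'|=\Big|-2m\,\frac{\rho'}{\rho}\,\eps^2|v'|^2+p'v^2\Big|\,\leq\,CF\qquad\text{on }[\eps,\delta].
$$
Hence $F\geq cM_\eps$ on this interval, where $M_\eps$ is the maximum of $F$ on it. Since $c_j\neq0$, Lemma \ref{lem:limit} gives $M_\eps\geq\delta\int_1^2v(\eps z)^2\,dz\geq c$.

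Fix a nonzero smooth function $\chi$ with support in $\op\delta/2,\delta\cl$ and with $0\leq\chi\leq1$. Multiplying (\ref{eq:mode}) by $\chi v\rho^m$ and integrating, we obtain
$$
\int\chi\,\big(\eps^2|v'|^2-p\,v^2\big)\rho^m\,dt=-\eps^2\int\chi'\,v\,v'\rho^m\,dt=O(\eps M_\eps).
$$
Therefore $2K_\eps\geq2\int\chi\,\eps^2|v'|^2\rho^m\,dt=\int\chi F\rho^m\,dt+O(\eps M_\eps)\geq(c-C\eps)M_\eps$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:trace}]
If $E=0$, then $U$ is a nonzero constant. If $K_\eps/(K_\eps+T_\eps)\to0$, then $K_\eps\to0$ by Lemma \ref{lem:T}, and Lemma \ref{lem:K} gives $c_j=0$ whenever $\mu_j<E$. In both cases $U(\cdot,0)=\sum_{\mu_j=E}c_j\phi_j$ is an eigenfunction of $B$.
\end{proof}

\section{Compressing a cusp}\label{sec:cusp}

Given a smooth metric $\gamma$ and a Lipschitz function $b$ on $\overline B$, we define
\begin{equation}\label{eq:X}
X(\gamma,b):=\{(x,t)\,:\,x\in B,\ t>b(x)\}\quad\text{with the metric}\quad dt^2+e^{-2t}\gamma .
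\end{equation}
For $t>\max b$, let $\bar u(t)$ be the mean of $u(\cdot,t)$ over $(B,\gamma)$. An eigenfunction $u$ is a \emph{cusp form} if $\bar u\equiv0$. The eigenvalue of a cusp form is positive, and each eigenfunction whose eigenvalue is at least $m^2/4$ is a cusp form (Lemma \ref{lem:basic}).

Let $f$ be a Lipschitz function on $\overline B$, and let $\eps_0>0$ be such that $0<1+\eps^2f<2$ on $\overline B$ for $\eps<\eps_0$. In this section we set
\begin{equation}\label{eq:Xeps}
X_\eps:=X\big(\eps^2|dx|^2,\,b_\eps\big),\qquad b_\eps:=\tfrac12\log(1+\eps^2f).
\end{equation}
The map $(x,t)\mapsto(\eps x,e^t)$ is an isometry from $X_\eps$ onto a domain of the hyperbolic upper half-space.

\begin{thm}\label{thm:criterion}
Suppose that no eigenfunction of $B$ is orthogonal to both $1$ and $f$. Then, for all but countably many $\eps\in\op0,\eps_0\cl$, the space $X_\eps$ has no cusp form.
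\end{thm}

The two orthogonality relations come from the following case of Green's formula.

\begin{lem}[Flux identity]\label{lem:flux}
Let $u$ be a cusp form of $X_\eps$ with eigenvalue $\lambda$, and let $h$ be its trace on the floor. If $G''+mG'+\lambda G=0$ on $\R$, then
$$
\int_Bh(x)\,G(b_\eps(x))\,dx=0 .
$$
\end{lem}

\begin{proof}
Let $\psi=-\lambda^{-1}e^{mt}G'$, so that $\psi'=e^{mt}G$. We test the eigenvalue equation with a smooth function of $t$ that equals $\psi$ for $t\leq1$ and vanishes for $t\geq2$. The region $\{t>1\}$ contributes nothing because $\bar u=0$. Thus
$$
0=\int_B\int_{b_\eps}^1\big(\psi'\,\partial_tu-\lambda\psi\,u\big)e^{-mt}\,dt\,dx
=\int_B\int_{b_\eps}^1\partial_t(Gu)\,dt\,dx=-\int_Bh\,G(b_\eps)\,dx,
$$
where the last equality uses $\bar u(1)=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:criterion}]
Suppose that cusp forms exist for uncountably many $\eps$. By Lemmas \ref{lem:family} and \ref{lem:dichotomy}, there exist an analytic function $\eps\mapsto\lambda_\eps$ on $\op0,\eps_0\cl$ and, for each $\eps$, a cusp form $u_\eps$ with eigenvalue $\lambda_\eps$ that satisfies the Feynman--Hellmann formula (\ref{eq:FH}). Let $E_\eps=\eps^2\lambda_\eps$, and define $K_\eps$, $T_\eps$ and $h_\eps$ as in \S\ref{sec:thin}. We claim that, as $\eps\to0$,
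\begin{equation}\label{eq:logder}
\eps\,\frac{d}{d\eps}\log E_\eps\,=\,\frac{2K_\eps}{K_\eps+T_\eps}+O(\eps).
\end{equation}

Indeed, $E_\eps$ is the quotient of $K_\eps+T_\eps$ by $\int u_\eps^2\,e^{-mt}\,dt\,dx$. By (\ref{eq:FH}), we may differentiate this quotient while keeping the function fixed in the coordinates $(x,s)$ of Lemma \ref{lem:family}. These are given by $t=s+\sigma$, where $\sigma=(1-s)_+\,b_\eps(x)$. In these coordinates, the derivative $\partial_t$, the horizontal gradient at fixed $t$, and the measure are respectively
$$
\frac{\partial_s}{1+\partial_s\sigma},\qquad
\nabla_x-\nabla_x\sigma\,\frac{\partial_s}{1+\partial_s\sigma},\qquad
e^{-m(s+\sigma)}(1+\partial_s\sigma)\,ds\,dx .
$$
Both $\sigma$ and $\eps\,\partial_\eps\sigma$ vanish for $s\geq1$ and have Lipschitz norm $O(\eps^2)$. We apply $\eps\,\partial_\eps$. The explicit factor $\eps^2$ in $K_\eps$ gives $2K_\eps$. The horizontal gradient gives a term bounded by
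$$
C\eps^2\int_{s<1}|\nabla_xu_\eps|\,|\partial_tu_\eps|\,\leq\,C\eps\,(K_\eps+T_\eps).
$$
All of the remaining terms, in the numerator and in the denominator, have relative size $O(\eps^2)$. This proves (\ref{eq:logder}).

By (\ref{eq:logder}), the function $\log E_\eps+C\eps$ is nondecreasing near $0$, and so $E_\eps$ has a limit $E\in[0,\infty\cl$. If $K_\eps/(K_\eps+T_\eps)$ is bounded below by a positive constant near $0$, then integration of (\ref{eq:logder}) gives $E=0$. In any case, Proposition \ref{prop:trace} applies to some sequence $\eps\to0$. So we may assume that $h_\eps$ converges in $L^2(B)$ to an eigenfunction $\phi$ of $B$.

Let $G_0$ and $G_1$ solve $G''+mG'+\lambda_\eps G=0$, with Cauchy data $(1,0)$ and $(0,1)$ at $t=0$. In the variable $z=t/\eps$ this equation has bounded coefficients. Hence $G_0(t)=1+O(\eps)$ and $G_1(t)=t\,(1+O(\eps))$ for $t=O(\eps^2)$. It follows that
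$$
G_0(b_\eps)\to1\qquad\text{and}\qquad2\eps^{-2}\,G_1(b_\eps)\to f
$$
uniformly on $B$. Lemma \ref{lem:flux} now gives $\int_B\phi=\int_B\phi f=0$, contrary to the hypothesis.
\end{proof}

\begin{remk}\label{remk:interval}
For each integer $k\geq1$ we have $\int_0^1x^2\cos(k\pi x)\,dx=2(-1)^k/(k\pi)^2\neq0$. So Theorem \ref{thm:criterion} applies to $B=\op0,1\cl$ and $f=-x^2$, with $\eps_0=1$. The spaces $X_\eps$ are then the right triangles of \cite{HJ18}, and we recover the fact that all but countably many of them have no cusp form.
\end{remk}

\section{Compressing Euclidean cones}\label{sec:cones}

We say that $B\subset\R^m$ is \emph{good} if no eigenfunction of $B$ is orthogonal to both $1$ and $|x|^2$. This notion depends on the position of the origin. A good set has simple Neumann spectrum, because an eigenspace of dimension at least two is orthogonal to $1$ and contains a nonzero function orthogonal to $|x|^2$.

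\begin{prop}\label{prop:cone}
If $B\subset\R^m$ is good, then, for all but countably many $\eps>0$, the cone
$$
\Sigma_\eps:=\{(\eps zx,\,z)\,:\,x\in B,\ 0<z<1\}\subset\R^{m+1}
$$
is good.
\end{prop}

\begin{proof}
Let $Y$ be the position vector in $\R^{m+1}$, let $z$ be its last coordinate, and let $r=|Y|$. Each $\Sigma_\eps$ is a linear image of $\Sigma_1$. By pulling back to $\Sigma_1$ we obtain an analytic family in the sense of Appendix \ref{sec:analytic}, with the constraint $L_\eps u=(\int u,\int r^2u)$. Suppose that the conclusion fails. Then Lemma \ref{lem:dichotomy} gives an analytic function $\lambda_\eps$ and, for each $\eps$, an eigenfunction $u_\eps$ of $\Sigma_\eps$ with eigenvalue $\lambda_\eps>0$ that is orthogonal to $1$ and $r^2$. For $E_\eps=\eps^2\lambda_\eps$, formula (\ref{eq:FH}) reads
\begin{equation}\label{eq:theta}
\eps\,\frac{d}{d\eps}\log E_\eps=2\,\theta_\eps,\qquad\text{where}\quad\theta_\eps:=\frac{\|\partial_zu_\eps\|^2}{\|\nabla u_\eps\|^2}\in[0,1].
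\end{equation}
In particular, $\theta_\eps$ is continuous in $\eps$, and $E_\eps$ has a finite limit $E$ as $\eps\to0$.

In the polar coordinates $Y=(1-t)\,(\eps x,1)/r_\eps(x)$, where $r_\eps(x)=(1+\eps^2|x|^2)^{1/2}$, the set $\Sigma_\eps$ is a thin cone in the sense of \S\ref{sec:thin}, with
$$
b_\eps=1-r_\eps,\qquad\gamma_\eps=r_\eps^{-2}\,|dx|^2-\eps^2r_\eps^{-4}\,(x\cdot dx)^2 .
$$
Conditions H1--H3 hold along each sequence $\eps\to0$. The floor is the face $\{z=1\}$, and $h_\eps(x)=u_\eps(\eps x,1)$. Since $|\partial_ru_\eps|\leq|\partial_zu_\eps|+C\eps\,|\nabla u_\eps|$, we have
\begin{equation}\label{eq:Ktheta}
\frac{K_\eps}{K_\eps+T_\eps}\,\leq\,2\theta_\eps+C\eps^2 .
\end{equation}

The normal component of $Y$ equals $1$ on the floor and $0$ on the rest of the boundary. Testing the eigenvalue equation with $r^2$ and using the divergence theorem, we get
$$
\lambda_\eps\int r^2u_\eps=2\int Y\cdot\nabla u_\eps=2\eps^m\int_Bh_\eps\,dx-2(m+1)\int u_\eps .
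$$
Hence
\begin{equation}\label{eq:first}
\int_Bh_\eps\,dx=0 .
\end{equation}
If $E$ were zero, then by Lemma \ref{lem:limit} a normalized subsequence of $h_\eps$ would converge to a nonzero constant, which is impossible by (\ref{eq:first}). Thus $E>0$.

To get a second identity, let $\omega=\omega_\eps=\sqrt{\lambda_\eps}$ and $k=(m+1)/2$, and let $J_k$ be the Bessel function of order $k$. The smooth radial function $\psi=-\omega^{-1}r^{1-k}J_{k-1}(\omega r)$ solves $-\Delta\psi=\lambda_\eps\psi$ in $\R^{m+1}$. Its gradient is $G(r)\,Y$, where $G(r)=r^{-k}J_k(\omega r)$. Testing with $\psi$ therefore gives
\begin{equation}\label{eq:second}
\int_Bh_\eps(x)\,G(r_\eps(x))\,dx=0 .
\end{equation}
We have $G'(1)=-\omega J_{k+1}(\omega)$, and $G''=O(\omega^{3/2})$ on $[1,2]$ as $\omega\to\infty$. Let
$$
\Gcal:=\big\{\omega\geq1\,:\,|J_{k+1}(\omega)|\geq\tfrac12\,\omega^{-1/2}\big\}.
$$
If $\omega_\eps\in\Gcal$, then, since $\omega_\eps=O(1/\eps)$, Taylor's formula gives uniformly on $B$
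\begin{equation}\label{eq:taylor}
\frac{G(r_\eps)-G(1)}{G'(1)}=(r_\eps-1)+O\big(\omega_\eps(r_\eps-1)^2\big)=\frac{\eps^2}{2}\,|x|^2+O(\eps^3).
\end{equation}

We now find a sequence $\eps\to0$ along which $\omega_\eps\in\Gcal$ and $\theta_\eps\to0$. Up to an error that tends to zero, $\omega^{1/2}J_{k+1}(\omega)$ is a sinusoid of amplitude $\sqrt{2/\pi}>\frac12$. Thus $\Gcal$ has infinite measure for $d\omega/\omega$. Because $E>0$, we have $\omega_\eps\to\infty$, and by (\ref{eq:theta}) the function $\log\eps\mapsto\log\omega_\eps$ is $1$-Lipschitz. So for each $\delta>0$ the set $\{\eps<\delta:\omega_\eps\in\Gcal\}$ has infinite measure for $d\eps/\eps$. On the other hand,
$$
\int_0^1\theta_\eps\,\frac{d\eps}{\eps}=\frac12\log\frac{E_1}{E}<\infty .
$$
Hence the infimum of $\theta_\eps$ on each of these sets is zero, and the sequence exists.

By (\ref{eq:Ktheta}) and Proposition \ref{prop:trace}, we may assume that along this sequence $h_\eps$ converges in $L^2(B)$ to an eigenfunction $\phi$ of $B$. From (\ref{eq:first}), (\ref{eq:second}) and (\ref{eq:taylor}) we obtain $\int_B\phi=\int_B|x|^2\phi=0$. This is impossible because $B$ is good.
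\end{proof}

The interval $\op0,1\cl$ is good by Remark \ref{remk:interval}, and a cone over a simplex is a simplex. By induction we obtain the following.

\begin{coro}\label{coro:simplex}
For each $m\geq1$ there exists a good simplex in $\R^m$.
\end{coro}

\section{Projective images of convex polytopes}\label{sec:proj}

In this section a \emph{cone} is a pointed convex polyhedral cone with nonempty interior in its ambient vector space. Let $\Dcal\subset\R^{m+1}$ be a cone. If $(\xi,\alpha):\R^{m+1}\to\R^m\times\R$ are linear coordinates such that $\alpha>0$ on $\Dcal\setminus\{0\}$, then the image of the interior of $\Dcal$ under $\xi/\alpha$ is a bounded convex open polytope. We call it a \emph{section} of $\Dcal$.

Suppose that $v$ generates an extreme ray of $\Dcal$ and that $H$ is a linear hyperplane that does not contain $v$. Let $\Dcal^\flat\subset H$ be the projection of $\Dcal$ along $v$. It is pointed: if $Y\in H$ and both $Y+av$ and $-Y+a'v$ lie in $\Dcal$, then their sum lies on the extreme ray, and so $Y=0$. For $Y\in\Dcal^\flat$, the line $Y+\R v$ meets $\Dcal$ in a closed half-line. Thus
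\begin{equation}\label{eq:epi}
\Dcal=\{Y+av\,:\,Y\in\Dcal^\flat,\ a\geq\ell(Y)\},
\end{equation}
where $\ell$ is convex, positively homogeneous and piecewise linear.

\begin{prop}\label{prop:section}
Each cone $\Dcal\subset\R^{m+1}$ has a good section.
\end{prop}

We flatten $\Dcal$ to a simplicial cone one ray at a time. Such projective degenerations go back to Benz\'ecri \cite{Ben}, and the idea of continuing analytically through a polytope with flat angles appears in \cite{HJ09}.

\begin{proof}
Say that $\Dcal$ \emph{splits off $k$ rays} if there is a decomposition $\R^{m+1}=\R w_1\oplus\dots\oplus\R w_k\oplus W$ and a cone $\Dcal'\subset W$ such that $\Dcal=\R_+w_1+\dots+\R_+w_k+\Dcal'$. Each cone splits off $0$ rays, and we use downward induction on $k$. If $k=m+1$, then each open simplex in $\R^m$ is a section of $\Dcal$, and Corollary \ref{coro:simplex} applies.

Let $k\leq m$. Choose $v$ that generates an extreme ray of $\Dcal'$, and hence of $\Dcal$. Let $H$ be spanned by $w_1,\dots,w_k$ and a complement of $\R v$ in $W$. With the notation of (\ref{eq:epi}), define for $\tau\in\R$
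$$
\Dcal_\tau:=\{Y+av\,:\,Y\in\Dcal^\flat,\ a\geq\tau\,\ell(Y)\}.
$$
For $\tau>0$ this is the image of $\Dcal$ under a linear isomorphism, and so it has the same sections as $\Dcal$. The cone $\Dcal_0=\Dcal^\flat+\R_+v$ splits off $k+1$ rays. By the induction hypothesis, there are coordinates $(\xi,\alpha)$ in which its section $B$ is good.

The map $Y+av\mapsto Y+(a+\tau\ell(Y))v$ is a positively homogeneous homeomorphism from $\Dcal_0$ onto $\Dcal_\tau$. For $|\tau|$ small we have $\alpha>0$ on $\Dcal_\tau\setminus\{0\}$, and this map induces a map $\Phi_\tau$ from $B$ onto the image $B_\tau$ of the interior of $\Dcal_\tau$ under $\xi/\alpha$. The map $\tau\mapsto\Phi_\tau$ is analytic for the Lipschitz norm, and $\Phi_0$ is the identity. In particular, $\Phi_\tau$ is bi-Lipschitz for $|\tau|$ small.

Pull back by $\Phi_\tau$ the Dirichlet energy of $B_\tau$, its $L^2$ norm, and the constraint $u\mapsto(\int u,\int|x|^2u)$. We get an analytic family on $H^1(B)$, over an open interval that contains $0$, and $\tau=0$ is not exceptional. By Lemma \ref{lem:dichotomy}, only countably many $\tau$ are exceptional. Hence $B_\tau$ is good for some $\tau>0$.
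\end{proof}

\section{Hyperbolic polytopes with one cusp}\label{sec:poly}

We return to the cone $\Ccal\subset\R^{n+1}$ of the introduction, and we set $m=n-1$. Apply (\ref{eq:epi}) to $\Ccal$ and $v_0$. By Proposition \ref{prop:section}, there are coordinates $(\xi,\alpha)$ on $H$ in which the section $B$ of $\Ccal^\flat$ is good. We use $(\xi,\alpha,a)$ as coordinates on $\R^{n+1}$, so that $v_0=(0,0,1)$, and we write $\ell(x)$ for $\ell(x,1)$. The interior rays of $\Ccal$ are generated by the vectors $(x,1,a)$ with $x\in B$ and $a>\ell(x)$.

For $q\in\Qcal$, let $\alpha_q:=-2q(v_0,\cdot)$. This linear form vanishes at $v_0$ and is positive at each of the other $v_i$.

\begin{lem}\label{lem:connected}
The set $\Qcal$ is connected.
\end{lem}

\begin{proof}
Let $\alpha'$ be a linear form that vanishes at $v_0$ and is positive at the other $v_i$. Complete it to coordinates $(\xi',\alpha',\beta')$ in which $v_0=(0,0,1)$. For $R$ large, the form $q=|\xi'|^2-\alpha'(\beta'+R\alpha')$ lies in $\Qcal$ and satisfies $\alpha_q=\alpha'$. So $q\mapsto\alpha_q$ is an open map from $\Qcal$ onto a convex set. Given $\alpha_q$, the condition on the signature says that $q$ is positive definite on $\ker\alpha_q/\R v_0$. Hence the fibers are convex, and $\Qcal$ is connected.
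\end{proof}

\begin{lem}\label{lem:coordinates}
The interior of $P_q$ is isometric to a space $X(\gamma_q,b_q)$ as in (\ref{eq:X}), where $q\mapsto\gamma_q$ is analytic for the $C^1$ norm and $q\mapsto b_q$ is analytic for the Lipschitz norm.
\end{lem}

\begin{proof}
We can write $q=|\xi_q|^2-\alpha_q\beta_q$, where $(\xi_q,\alpha_q,\beta_q)$ are linear coordinates and $\xi_q(v_0)=0$. The formulas $x'=\xi_q/\alpha_q$ and $e^t=\sqrt{-q}/\alpha_q$ give the usual horospherical coordinates, in which the hyperbolic metric is $dt^2+e^{-2t}|dx'|^2$. At the point $(x,1,a)$ we have $x'=\xi_q(Z_q(x))$, where $Z_q(x)=(x,1,0)/\alpha_q(x,1,0)$. Moreover, $-q(x,1,a)$ is an increasing affine function of $a$. Since $\alpha_q(dZ_q)=0$, the lemma holds with
$$
\gamma_q=q(dZ_q),\qquad b_q(x)=\log\frac{\sqrt{-q(x,1,\ell(x))}}{\alpha_q(x,1,0)} .
$$
Indeed, the functions $-q(x,1,\ell(x))$ and $\alpha_q(x,1,0)$ are positive on $\overline B$ and depend linearly on $q$. The first is Lipschitz and the second is affine in $x$.
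\end{proof}

Because $B$ is good, its spectrum is simple and $\int_B|x|^2\phi_j\neq0$ for each $j\geq1$. So for each $j\geq1$ there is at most one $\eta$ such that $\phi_j$ is orthogonal to $\eta\ell-|x|^2$. We fix $\eta>0$ outside of this countable set. Then $f:=\eta\ell-|x|^2$ satisfies the hypothesis of Theorem \ref{thm:criterion}. Define
\begin{equation}\label{eq:qeps}
q_\eps:=\eps^2|\xi|^2-\alpha\,(\alpha+\eta\,\eps^2a).
\end{equation}
This form has signature $(n,1)$, and we have $\alpha_{q_\eps}=\eta\eps^2\alpha$ and $-q_\eps(x,1,\ell(x))=1+\eps^2f(x)$. Hence $q_\eps\in\Qcal$ for small $\eps$. The translation $t\mapsto t+\log(\eta\eps^2)$ identifies $X(\gamma_{q_\eps},b_{q_\eps})$ with the space $X_\eps$ of (\ref{eq:Xeps}).

By Lemma \ref{lem:basic}, the following statement implies Theorem \ref{thm:main}.

\begin{thm}\label{thm:nocusp}
The set $\Zcal$ of $q\in\Qcal$ such that $P_q$ has a cusp form is meagre and has Lebesgue measure zero.
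\end{thm}

\begin{proof}
Let $O$ be an open ball whose closure lies in $\Qcal$. After a fixed translation in $t$, we have $b_q<1$ for all $q\in O$. By Lemmas \ref{lem:coordinates}, \ref{lem:family} and \ref{lem:ball}, either $O\subset\Zcal$, or $\Zcal\cap O$ is meagre and has measure zero. Two balls that intersect must satisfy the same alternative. By Lemma \ref{lem:connected}, all of the balls satisfy the same alternative. Theorem \ref{thm:criterion} gives some $\eps$ with $q_\eps\notin\Zcal$, and so it is the second alternative that holds.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:constants}]
By Theorem \ref{thm:main}, it suffices to show that the set of $q$ such that $P_q$ has an eigenvalue in $\op0,m^2/4\cl$ is not dense in $\Qcal$. Suppose that it is dense. Let $\eps$ run through a sequence that tends to zero, and for each $\eps$ choose a point of this set close to the form $q_\eps$ of (\ref{eq:qeps}). By Lemma \ref{lem:coordinates}, we can take these points so close that, after the translation in $t$ used above, the corresponding polytopes are thin cusps that satisfy H1 and H2. Each has an eigenfunction $u_\eps$ with eigenvalue $s_\eps(m-s_\eps)$, where $0<s_\eps<m/2$. Thus H3 holds with $E=0$.

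Normalize $u_\eps$ by (\ref{eq:norm}). By Lemma \ref{lem:limit}, we may assume that $U_\eps$ converges to a nonzero constant $A$. Since $u_\eps$ is square-integrable, equation (\ref{eq:mode}) with $j=0$ gives $\bar u_\eps(t)=A_\eps e^{s_\eps t}$ for $t\geq\eps$, and so $A_\eps\to A$. By (\ref{eq:norm}), the region $\{t<\eps\}$ contributes $O(\eps)$ to the integral of $u_\eps$. Hence
$$
\int u_\eps\,e^{-mt}\,dt\,d\gamma_\eps=\mathrm{vol}(B,\gamma_\eps)\,A_\eps\,\frac{e^{-(m-s_\eps)\eps}}{m-s_\eps}+O(\eps).
$$
The right-hand side is nonzero for small $\eps$. But $u_\eps$ is orthogonal to the constants, a contradiction.
\end{proof}

\appendix

\section{Analytic eigenbranches with a linear constraint}\label{sec:analytic}

The dichotomy below is a variant of the one in \S3 of \cite{HJ18}. Let $V$, $H$ and $W$ be real Hilbert spaces, with $V$ compactly and densely embedded in $H$. An \emph{analytic family} over an open set $O\subset\R^d$ consists of bounded symmetric forms $\af_p\geq0$ on $V$ and $\nf_p$ on $H$, and of bounded linear maps $L_p:V\to W$, all real-analytic in $p\in O$ for the operator norms. We require that $\nf_p$ be coercive on $H$ and that $\af_p+\nf_p$ be coercive on $V$. An eigenvector is a nonzero $u\in V$ with $\af_p(u,\cdot)=\lambda\,\nf_p(u,\cdot)$ on $V$. The parameter $p$ is \emph{exceptional} if $\ker L_p$ contains an eigenvector.

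When $O$ is an interval, the Kato--Rellich theory (\cite{Kato}, Chapter VII) provides analytic maps $\lambda_i:O\to\R$ and $u_i:O\to V$ such that, for each $p$, the $u_i(p)$ form an $\nf_p$-orthonormal basis of eigenvectors with eigenvalues $\lambda_i(p)$. (The theory applies to the compact operator that represents $\nf_p$ with respect to $\af_p+\nf_p$. No branch escapes to infinity inside $O$, because $|\lambda_i'|\leq C(1+\lambda_i)$ locally.)

\begin{lem}\label{lem:dichotomy}
Suppose that $O$ is an interval and that uncountably many parameters are exceptional. Then every parameter is exceptional. More precisely, there exist an analytic function $\lambda:O\to\R$ and, for each $p\in O$, an eigenvector $u\in\ker L_p$ with eigenvalue $\lambda(p)$ such that
\begin{equation}\label{eq:FH}
\lambda'(p)\,\nf_p(u,u)=(\partial_p\af_p)(u,u)-\lambda(p)\,(\partial_p\nf_p)(u,u).
\end{equation}
\end{lem}

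\begin{proof}
For each function $\lambda$ among the $\lambda_i$, let $I_\lambda$ be the finite set of $i$ with $\lambda_i\equiv\lambda$, and let $D_\lambda(p)$ be the Gram determinant of the vectors $L_pu_i(p)$, $i\in I_\lambda$. The function $D_\lambda$ is analytic. Distinct branches meet at only countably many parameters. Any other exceptional parameter is a zero of some $D_\lambda$. Hence some $D_\lambda$ vanishes identically, and for each $p$ the span of the $u_i(p)$, $i\in I_\lambda$, contains a nonzero $u\in\ker L_p$.

For $i,j\in I_\lambda$, differentiate $\af_p(u_i,v)=\lambda\,\nf_p(u_i,v)$ and then take $v=u_j(p)$. This gives $(\partial_p\af_p-\lambda\,\partial_p\nf_p)(u_i,u_j)=\lambda'\,\delta_{ij}$, and (\ref{eq:FH}) follows.
\end{proof}

\begin{lem}\label{lem:ball}
If $O$ is a ball and some $p_0\in O$ is not exceptional, then the exceptional set is meagre and has Lebesgue measure zero.
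\end{lem}

\begin{proof}
For each $\Lambda$, the set of $p$ such that $\ker L_p$ contains an eigenvector with eigenvalue at most $\Lambda$ is closed in $O$. Indeed, along a convergent sequence of parameters, normalized eigenvectors of this kind have a subsequence that converges weakly in $V$ and strongly in $H$. So the exceptional set is a countable union of closed sets. By Lemma \ref{lem:dichotomy}, it meets each line through $p_0$ in a countable set. Integration in polar coordinates shows that it has measure zero, and hence each of the closed sets is nowhere dense.
\end{proof}

\section{The spectrum of a domain with one cusp}\label{sec:spectrum}

We recall the truncation of Lax and Phillips \cite{LP}, in the form used in \cite{CdV} and \cite{HJ18}. Let $X=X(\gamma,b)$. After a translation in $t$, which rescales $\gamma$, we may suppose that $b<1$. Define
$$
V(X):=\{u\in H^1(X)\,:\,\bar u(t)=0\ \text{ for }t\geq2\}.
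$$
The Poincar\'e inequality on $(B,\gamma)$ gives
\begin{equation}\label{eq:poincare}
\int_{t>2}e^{2t}u^2\,\leq\,C\int_X|\nabla u|^2\qquad\text{for }u\in V(X).
\end{equation}
Together with Rellich's theorem on the regions $\{t<R\}$, this shows that the embedding of $V(X)$ into $L^2(X)$ is compact.

\begin{lem}\label{lem:basic}
Each eigenfunction of $X$ with eigenvalue at least $m^2/4$ is a cusp form. There are only finitely many eigenvalues below $m^2/4$, counted with multiplicity.
\end{lem}

\begin{proof}
The mean of an eigenfunction satisfies $\bar u''-m\bar u'+\lambda\bar u=0$. For $\lambda\geq m^2/4$, no nonzero solution is square-integrable at infinity with respect to $e^{-mt}dt$.

If $u\in H^1(X)$ and $\bar u(2)=0$, then $u$ is the sum of $\bar u\,\mathbf 1_{t>2}$ and an element of $V(X)$. The two terms are orthogonal in $L^2$ and for the energy. The Rayleigh quotient of the first is at least $m^2/4$, as one sees by writing $\bar u=e^{mt/2}w$. By compactness, the same bound holds on a subspace of finite codimension in $V(X)$. The second assertion now follows from the min-max principle.
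\end{proof}

\begin{lem}\label{lem:family}
Suppose that $p\mapsto\gamma_p$ and $p\mapsto b_p$ are analytic on $O$, for the $C^1$ norm and the Lipschitz norm respectively, and that $b_p<1$ on $\overline B$. Then the energies and the $L^2$ norms on the spaces $V(X(\gamma_p,b_p))$ define an analytic family, with a constraint $L_p$ such that the eigenvectors in $\ker L_p$ are exactly the cusp forms of $X(\gamma_p,b_p)$.
\end{lem}

\begin{proof}
The substitution $t=s+(1-s)_+\,b_p(x)$ identifies $X=X(\gamma_p,b_p)$ with $X_0=X(|dx|^2,0)$ by a bi-Lipschitz map, and $t=s$ for $s\geq1$. By (\ref{eq:poincare}), the map $u\mapsto w=u\sqrt{\det\gamma_p}$ is an isomorphism from $V(X)$ onto the fixed space $V:=V(X_0)$. Let $H$ be the closure of $V$ in $L^2(X_0)$. The energy of $u$ is the integral, with respect to $e^{-ms}\,ds\,dx$, of a quadratic form in $(\partial_sw,\ e^s\nabla_xw,\ e^sw)$ whose coefficients are analytic in $p$ with values in $L^\infty$. By (\ref{eq:poincare}) it is analytic as a form on $V$. In the same way, the square of the $L^2$ norm of $u$ is analytic as a form on $H$. Let $L_pw\in L^2(\op1,2\cl)$ be the function $s\mapsto\int_Bw(x,s)\,dx$. We have defined an analytic family, and $L_pw=0$ if and only if $\bar u$ vanishes for $t\geq1$.

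A cusp form is therefore an eigenvector in $\ker L_p$. Conversely, let $u$ be an eigenvector in $\ker L_p$. Each $v\in H^1(X)$ is the sum of an element of $V(X)$ and of $\chi(t)\bar v(t)$, where $\chi$ is smooth, vanishes for $t\leq1$ and equals $1$ for $t\geq2$. Since $\bar u=0$ for $t\geq1$, the function $\chi\bar v$ is orthogonal to $u$ in $L^2$ and for the energy. Hence $u$ is an eigenfunction of $X$. Its mean solves a linear differential equation and vanishes for $t\geq1$, and so $u$ is a cusp form.
\end{proof}

\end{document}
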